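\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{{\cal K}}
\newcommand{\Pres}{{\cal P}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{The $q$-boson model and the asymptotics of\\
Hall--Littlewood Young diagrams and plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The {\it Hall--Littlewood measures} on Young diagrams and plane partitions
\cite{Vul,FW,BC} depend on a parameter $0\le t<1$. For $t=0$ they describe
free fermions, and their asymptotics is classical. It includes the limit shape
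of a Plancherel diagram \cite{LS,VK}, the Gaussian fluctuations around it
\cite{Ker}, the Tracy--Widom law for the first row \cite{BDJ}, and the
corresponding theory of plane partitions \cite{CK,OR,Ken}. For $t>0$ the
particles interact and the determinantal structure is lost.

In this paper we find the {\it limit shape} and the {\it global fluctuations}
for every fixed $t$. We build on N.~V.~Tsilevich's paper \cite{Ts}, which
extends the work of N.~M.~Bogoliubov \cite{Bog}. It identifies the creation
operator of the {\it $q$-boson model}, $t=q^2$, with a vertex operator in the
algebra of symmetric functions. We deduce that a Hall--Littlewood measure is
the exact ground state of a $q$-boson chain in a linear potential
(Sec.~\ref{sec:model}). The Bethe Ansatz controls this chain locally, and the
Heisenberg algebra of symmetric functions controls it globally.

We begin with Young diagrams. Suppose that the power sums of the specialization
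grow as $p_k\sim\theta a_k$, and put $W(\xi)=2\sum_k(1-t^k)a_k\cos k\xi$. Then
the column with number $\theta x$ has length about $\theta\omega(x)$, where
$$
\omega(x)=\frac1{2\pi}\int_{-\pi}^\pi v_x(\xi)\,d\xi,\qquad
v_x=\max(0,\;W-x+\K v_x),
$$
and $\K$ is the convolution with the Poisson kernel of radius $t$
(Theorem~\ref{th:shape}). The second formula is the zero-temperature Yang--Yang
equation \cite{YY}. Thus the limit shape is the graph of the {\it pressure of
the $q$-boson gas} as a function of the chemical potential. For the phase model
$q=0$ with $W=2\cos\xi$, it is the Logan--Shepp--Vershik--Kerov curve. We also
prove a central limit theorem with an explicit covariance
(Theorem~\ref{th:clt}) and the Tracy--Widom law for the first row
(Theorem~\ref{th:tw}).

The main application is to plane partitions (Theorem~\ref{th:pp}). We compute
their limit surface and prove that the fluctuations converge to an
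{\it inhomogeneous Gaussian free field}. In explicit coordinates its action is
$\frac\pi2\int K^{-1}|\nabla h|^2$, where the Luttinger parameter $K$, the
square of the dressed charge, varies along the surface.

Earlier results for fixed $t>0$ concern the first columns of the diagram, that
is, the boundary of the base of the plane partition; see \cite{Dim,ABW}. The
global shape and fluctuations were found in \cite{Ahn} for Macdonald parameters
tending to $1$, a regime that leads to the ordinary free field. Inhomogeneous
free fields were predicted for interacting models in \cite{BD,GBDJ}. Free field
limits of interacting models over a flat background were proved in
\cite{GMT,DKLM}, and explicit limit shapes of the five-vertex model were found
in \cite{dGKW}; see also \cite{KP}. To our knowledge, the limit shapes below
are new for $t>0$, and a free field with an essentially variable $K$ (see the
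last remark of the paper) has not been derived before for a curved interface.

Three ingredients have precedents. For free fermions, the description of a
Schur measure as a ground state in a linear potential is used in \cite{PS,BBW}.
Jack measures are treated as coherent states in \cite{Moll}. The division of a
trapped gas into homogeneous boxes is standard \cite{LSY}. We do not treat
local correlation functions or plane partitions confined to a box.

\section{$q$-Boson model and Hall--Littlewood measures}
\label{sec:model}

\subsection{Hall--Littlewood measures}

We fix $0\le t<1$ and use the notation of \cite[Ch.~III]{Mac}. A diagram $\la$
has $n_y$ rows of length $y$, so that its $y$th column has length
$\la'_y=n_y+n_{y+1}+\ldots$. Let $P_\la$ and $Q_\la=b_\la P_\la$ be the
Hall--Littlewood functions, where $b_\la=\prod_{y\ge1}(t;t)_{n_y}$ and
$(z;t)_n=\prod_{i=0}^{n-1}(1-zt^i)$. Let $\cal F$ be the completion of the
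algebra of symmetric functions $\La$ in which the vectors
$e_\la=b_\la^{1/2}P_\la$ are orthonormal. Functions of $\la$ are regarded as
diagonal operators. In particular, $E=|\la|=\sum yn_y$.

Let $J_k$ be the multiplication by $(1-t^k)p_k$. Then
$J_k^*=k\,\partial/\partial p_k$, and
\be
[J_k^*,J_l]=k(1-t^k)\delta_{kl},\qquad
E=\sum_{k\ge1}\frac{J_kJ_k^*}{1-t^k},\qquad
Q(u)=\exp\sum_{k\ge1}\frac{u^k}{k}J_k,
\label{heis}
\ee
where $Q(u)$ is the multiplication by $\sum_r Q_{(r)}u^r$. Unbounded operators
are considered on the domain ${\cal D}=\bigcap_m{\rm Dom}\,E^m$.

Consider real specializations $A$ of $\La$ depending on a parameter
$\theta\to\infty$. We assume throughout that
\be
p_k(A)=\theta a_k(\theta),\qquad a_k(\theta)\to a_k,\qquad
|a_k(\theta)|\le Cs^k\quad\mbox{for some }s<1,
\label{assume}
\ee
and that not all $a_k$ vanish. Constants denoted by $C$ do not depend on
$\theta$. The {\it Hall--Littlewood measure} is
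$$
\Prob(\la)=P_\la(A)Q_\la(A)\exp\Big(-\sum_k\frac{1-t^k}{k}p_k(A)^2\Big).
$$
Put
$$
V(\xi)=2\sum_ka_k\cos k\xi,\qquad W(\xi)=2\sum_k(1-t^k)a_k\cos k\xi,
$$
and define $W_\theta$ in the same way using $a_k(\theta)$.

Let $D=\exp\big(\sum_k p_k(A)(J_k-J_k^*)/k\big)$. This unitary Weyl operator
preserves $\cal D$ and satisfies $D^*J_kD=J_k+(1-t^k)p_k(A)$.

\begin{proposition}
\label{prop:ground}
Let $\Omega=D1$. Then $\Prob(\la)=|\langle e_\la,\Omega\rangle|^2$. The operator
$$
H=DED^*=E-\theta\sum_ka_k(\theta)(J_k+J_k^*)+\theta^2\sum_k(1-t^k)a_k(\theta)^2
$$
has spectrum $\{0,1,2,\ldots\}$, and its kernel is spanned by $\Omega$.
\end{proposition}

\begin{proof}
The unit vector $\Omega$ is proportional to $\exp(\sum p_k(A)J_k/k)1$. By the
Cauchy identity, this is $\sum_\la P_\la(A)Q_\la$. The rest follows from
(\ref{heis}).
\end{proof}

\subsection{$q$-Boson model}

Let $\beta|n\rangle=\sqrt{1-t^n}\,|n-1\rangle$, $n\ge0$. Up to the factor
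$\sqrt{1-t}$, the operators $\beta,\beta^*$ are the $q$-boson operators with
$q^2=t$. Place a copy $\beta_y$ at each site $y$ of a ring, an interval, or a
half-line. Attach a variable $u_e$ to each edge $e=(y-1,y)$, and put
\be
{\cal T}=\sum_S\;\prod_{e\in S}u_e\prod_{[c,d]}\beta_c\beta_d^*.
\label{T}
\ee
Here $S$ runs over finite sets of edges and $[c,d]$ runs over the maximal paths
contained in $S$. For a full ring the last product is empty.

On a ring of $L$ sites with all $u_e=u$, the operator (\ref{T}) is the transfer
matrix of the $q$-boson model. To describe its spectrum, set
$$
\K(\xi)=\sum_{k\in\mathbb Z}t^{|k|}e^{ik\xi}=\frac{1-t^2}{|1-te^{i\xi}|^2},\qquad
\vartheta(\xi)=\int_0^\xi\K,\qquad
\oint f=\frac1{2\pi}\int_{-\pi}^\pi f(\xi)\,d\xi.
$$
We also write $(\K f)(\xi)=\oint\K(\xi-\cdot)f$. Thus $W=V-\K V$.

We use the following known facts. The eigenvalues are computed in \cite{BIK},
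and completeness and orthogonality are proved in \cite{vD}; see \cite{Kor,vD2}
for the identification of the two settings. The $N$-particle space of the ring
has an orthonormal basis of common eigenvectors of the transfer matrices. Each
eigenvector corresponds to real numbers $\xi_1,\ldots,\xi_N$, distinct modulo
$2\pi$, that satisfy the {\it Bethe equations}
\be
L\xi_j+\sum_l\vartheta(\xi_j-\xi_l)\in2\pi\Big({\mathbb Z}+\frac{N-1}2\Big).
\label{bethe}
\ee
Its eigenvalue is
\be
\prod_j\frac{1-tue^{i\xi_j}}{1-ue^{i\xi_j}}
+u^L\prod_j\frac{t-ue^{i\xi_j}}{1-ue^{i\xi_j}}.
\label{eig}
\ee

\begin{lemma}
\label{l:ring}
Let $v\ge0$ be a Lipschitz function on the circle, with total variation
${\rm var}\,v$. For every $N$ and every Bethe eigenvector,
$$
\sum_j(v-\K v)(\xi_j)\le L\oint v+{\rm var}\,v.
$$
\end{lemma}

\begin{proof}
The function $\nu(\xi)=\frac1{2\pi}\big(L\xi+\sum_l\vartheta(\xi-\xi_l)\big)$
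increases, and it gains the integer $L+N$ over a period. By (\ref{bethe}), the
arcs $|\nu(\xi)-\nu(\xi_j)|<1/2$ are disjoint on the circle. Each has
$d\nu$-measure one. Hence
$$
\sum_jv(\xi_j)\le\int v\,d\nu+{\rm var}\,v
=L\oint v+\sum_j(\K v)(\xi_j)+{\rm var}\,v.\qedhere
$$
\end{proof}

\subsection{Realization of the power sums by local operators}

Identify $e_\la$ with $|n_1\rangle\otimes|n_2\rangle\otimes\ldots$, and add a
site $0$ at which $\beta_0$ is replaced by the number $1$. By
\cite[Prop.~3]{Ts}, the operator (\ref{T}) on this half-line, with all $u_e=u$,
equals $Q(u)$. This is the Pieri rule written in the basis $e_\la$: the edge
$(y-1,y)$ belongs to $S$ when a cell is added to the $y$th column.

\begin{proposition}
\label{prop:local}
There is a decomposition $J_k=\sum_{y\ge0}J_{k,y}$ with the following properties.

{\rm(a)} The operator $J_{k,y}$ acts on the sites $y,\ldots,y+k$, and
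$\|J_{k,y}\|\le13k$. For $y\ge1$ these operators are translates of one another,
and $J_{k,y}$, $J^*_{k,y}$ vanish when these sites are empty.

{\rm(b)} It is a finite sum of bounded operators, each of which adds prescribed
numbers of cells, $k$ in all, to the columns $y+1,\ldots,y+k$.

{\rm(c)} On a ring of $L>k$ sites, the sum of the $L$ translates of $J_{k,1}$
has the eigenvalue $(1-t^k)\sum_je^{ik\xi_j}$ on each Bethe eigenvector.
\end{proposition}

\begin{proof}
Expand $\log{\cal T}$ as a formal series in the variables $u_e$. Suppose that
only two groups of edges with no common site are retained. Then $\cal T$ is a
product of two commuting factors, so $\log{\cal T}$ has no mixed terms.
Therefore the edges occurring in any monomial of $\log{\cal T}$ form a
connected set. If this set is a path, the coefficient does not depend on the
rest of the graph.

Let $J_{k,y}/k$ be the sum of the coefficients of the monomials of degree $k$
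whose path starts at $y$. The coefficient of $\prod u_e^{m_e}$ transports $m_e$
particles across each edge $e$. Together with (\ref{heis}) and (\ref{eig}),
this gives all the assertions except the norm bound.

Apply Lemma~\ref{l:ring} to $v=1+\cos(k\xi+c)$ with arbitrary real $c$. It
shows that the normal operator in (c) has norm at most $L+4k$. For an interval
$I$ of $|I|$ sites, let $J_k[I]/k$ be the coefficient of $u^k$ in
$\log{\cal T}$ on $I$. Complete $I$ to a ring by $k$ new sites, and compress the
operator in (c) to the configurations in which the new sites are empty. A
monomial can contribute only if it has equal exponents on the $k+1$ new edges.
Its degree is $k$, so these exponents vanish. Hence the compression is
$J_k[I]$, and $\|J_k[I]\|\le|I|+5k$. Since
$$
J_{k,y}=J_k[y,y+k]-J_k[y+1,y+k],
$$
the bound follows for $y\ge1$.

At its leftmost site $J_{k,y}$ involves only powers of $\beta$. The unit vectors
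$f_n=n^{-1/2}\sum_{n\le j<2n}|j\rangle$ satisfy $\beta f_n-f_n\to0$. Testing on
them at that site gives the bound for $y=0$.
\end{proof}

In particular, $J_1=\sum_y\beta_y\beta_{y+1}^*$. So if only $a_1(\theta)$ is
nonzero, $H$ is the usual $q$-boson Hamiltonian in the linear potential
$\sum yn_y$, with a reservoir at the origin.

\section{Limit shape and fluctuations of Young diagrams}

\subsection{Pressure of the $q$-boson gas}

Let $w$ be a real Lipschitz function on the circle with $\oint w<0$. Let $v[w]$
be the increasing limit of the iterations of $v\mapsto\max(0,w+\K v)$ started at
$0$. Put $\Gamma=\{v[w]>0\}$. Define the {\it pressure} and the {\it density of
Bethe roots} by
$$
\Pres(w)=\oint v[w],\qquad\sigma[w]=\sum_{m\ge0}(\ind_\Gamma\K)^m\ind_\Gamma.
$$
For $x>0$ we write
$$
v_x=v[W-x],\qquad\sigma_x=\sigma[W-x],\qquad\omega(x)=\Pres(W-x).
$$

\begin{lemma}
\label{l:pressure}
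{\rm(a)} The functions $v[w]$ and $\sigma[w]$ are bounded, locally uniformly in
$w$ with respect to the supremum norm. The functional $\Pres$ is convex and
locally Lipschitz.

{\rm(b)} If $w$ is real analytic and $\phi$ is real and Lipschitz, then
$\frac d{d\eps}\Pres(w+\eps\phi)|_{\eps=0}=\oint\phi\,\sigma[w]$.

{\rm(c)} We have $\omega(x)>0$ exactly for $x<\max W$, and
$$
\omega'(x)=-\oint\sigma_x,\qquad v_{0+}=V-\min V,\qquad
\int_0^\infty\omega(x)\,dx=\sum_k(1-t^k)a_k^2.
$$
\end{lemma}

\begin{proof}
(a) Let $\eta=-\oint w$, and let $h$ solve $h-\K h=w+\eta$ with $\min h=0$. If
$\|w'-w\|_\infty\le\eta/2$, then $w'+\K h\le h-\eta/2$. By induction all the
iterations for $w'$ are at most $h$, and $\{v[w']>0\}\subset\{h>\eta/2\}$. This
set misses a fixed arc, and the kernel $\K$ is bounded below. So the series for
$\sigma[w']$ converges uniformly.

Let $v=v[w]$. For any bounded $\sigma$ with $0\le\sigma\le1+\K\sigma$,
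\be
\oint w\sigma\le\oint(v-\K v)\sigma=\oint v(\sigma-\K\sigma)\le\oint v.
\label{dual}
\ee
The function $\sigma[w]$ satisfies these constraints and gives equality. Thus
$\Pres(w)$ is the maximum of $\oint w\sigma$, which proves (a).

(b) The analytic function $w+\K v$ is not identically zero, since otherwise
$v=0$ and $w=0$. So it has finitely many zeros. Equality in (\ref{dual}) now
forces $\sigma=0$ a.e.\ outside $\Gamma$ and $\sigma=1+\K\sigma$ a.e.\ on
$\Gamma$, that is, $\sigma=\sigma[w]$. As $\eps\to0$, each weak-$*$ limit point
of $\sigma[w+\eps\phi]$ is a maximizer for $w$, and hence equals $\sigma[w]$. It
remains to use the inequalities
$$
\eps\oint\phi\,\sigma[w]\le\Pres(w+\eps\phi)-\Pres(w)
\le\eps\oint\phi\,\sigma[w+\eps\phi].
$$

(c) The first two assertions follow from the definition and from (b). By the
proof of (a), $0\le v_x\le V-\min V$. The monotone limit $v_{0+}$ satisfies
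$v_{0+}\ge W+\K v_{0+}$. The two sides have equal means, so they coincide a.e.
It follows that $\K v_{0+}-\K V$ is constant, and then $v_{0+}-V$ is constant by
the equation for $v_x$. The two bounds give $v_{0+}=V-\min V$.

On $\Gamma=\{v_x>0\}$ we have
$v_{x'}\ge W-x'+\K(\ind_\Gamma v_{x'})$, with equality for $x'=x$. Iterating
gives $v_{x'}\ge v_x-(x'-x)\sigma_x$ on $\Gamma$, and this is trivially true
outside $\Gamma$. So $v_x(\xi)$ is convex in $x$ with subgradient
$-\sigma_x(\xi)$, and $\int_0^\infty\sigma_x\,dx=V-\min V$. Equality in
(\ref{dual}) reads $\oint W\sigma_x=\omega-x\omega'$. Integrating over $x$, we
get $2\int\omega=\oint WV=2\sum(1-t^k)a_k^2$.
\end{proof}

\subsection{Limit shape}

From now on $g$ denotes a real continuous function with compact support in
$(0,\infty)$. The next proposition says that a state of low energy has the root
density $\sigma_x$ near the site $\theta x$.

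\begin{proposition}
\label{prop:lda}
Let $(O_y,\phi)$ be either $(n_y,1)$ or $(J_{k,y},(1-t^k)e^{ik\xi})$. Put
$$
Y=\frac1\theta\sum_yg(y/\theta)O_y,\qquad
c=\int_0^\infty g(x)\Big(\oint\phi\,\sigma_x\Big)dx,
$$
and let $\Psi=\Psi_\theta\in\cal D$ be a bounded family of vectors.

{\rm(a)} If $\langle\Psi,H\Psi\rangle=o(\theta^2)$, then
$\langle\Psi,(Y-c)\Psi\rangle\to0$.

{\rm(b)} If $O_y=J_{k,y}$ and $\|H\Psi\|=o(\theta^2)$, then $(Y-c)\Psi\to0$ and
$(Y^*-c)\Psi\to0$ in norm.
\end{proposition}

\begin{proof}
Note that $c$ is real, since $\sigma_x$ is even.

(a) Passing to real and imaginary parts, we may take $O_y$ self-adjoint and
$\phi$ real. We claim that for every small real $\eps$, as quadratic forms,
\be
\theta^{-2}H-\eps Y\ge\int_0^\infty
\big[\Pres(W-x)-\Pres(W-x+\eps g(x)\phi)\big]dx-o(1).
\label{lda}
\ee
Evaluating this on $\Psi$ and letting $\eps\to0$ from both sides gives (a), by
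Lemma~\ref{l:pressure}(a,b).

To prove (\ref{lda}), write
$$
\theta^{-2}H=\sum_k(1-t^k)a_k(\theta)^2+\frac1\theta\sum_{y\ge0}h_y,\qquad
h_y=\frac y\theta n_y-\sum_ka_k(\theta)(J_{k,y}+J_{k,y}^*).
$$
By Lemma~\ref{l:pressure}(c), the first sum tends to
$\int_0^\infty\Pres(W-x)\,dx$. Choose a small $\delta$ and a large $R$ with
${\rm supp}\,g\subset(\delta,R)$. The sites $y<\delta\theta$ contribute at least
$-C\delta$. By Proposition~\ref{prop:local}(a),
$$
\pm(J_{k,y}+J_{k,y}^*)\le26k(n_y+\ldots+n_{y+k})\qquad(y\ge1).
$$
Hence $\sum_{y\ge R\theta}h_y\ge0$ if $R$ is large enough.

On the remaining sites, discard the terms with $k>M$ and replace $a_k(\theta)$
by $a_k$. The error has norm at most $CR\sum_{k>M}ks^k+o(1)$. Divide these sites
into blocks of $L$ consecutive sites, with $L$ fixed and large, moving the
endpoint $R\theta$ slightly if necessary. In a block near $\theta x$, replace
the coefficients of the bounded terms by their values at $x$, and replace the
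coefficient of $n_y$ by its minimum over the block. Finally, remove the terms
that leave the block and add those that close it into a ring. This last step
changes $\sum(h_y-\eps g(y/\theta)O_y)$ by at most $C_M$ per block.

By Proposition~\ref{prop:local}(c), the resulting ring operator has the
eigenvalues $-\sum_jw(\xi_j)$. Here
$$
w=W^{(M)}-x+\eps g(x)\phi+o(1),
$$
$W^{(M)}$ is the truncated Fourier series of $W$, and $o(1)$ is a constant. The
function $v=v[w]=\max(0,w+\K v)$ has variation bounded uniformly over the
blocks, and $w\le v-\K v$. By Lemma~\ref{l:ring}, the ring operator is at least
$-L\Pres(w)-C$, whatever the number of particles. Sum over the blocks. Letting
$\theta\to\infty$, then $L\to\infty$, $M\to\infty$, and $\delta\to0$, we obtain
(\ref{lda}).

(b) Now $Y$ is bounded uniformly in $\theta$, and $[E,Y]=kY$. Each $J_{k,y}$
commutes with all but $k+l+1$ of the operators $J_{l,y'}$, and likewise for
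their adjoints. Hence $\|[H,Y]\|=O(\theta)$, and $\Psi'=(Y-c)\Psi$ also
satisfies $\|H\Psi'\|=o(\theta^2)$. By (a) and polarization,
$\|\Psi'\|^2=\langle\Psi',(Y-c)\Psi\rangle\to0$. The same argument applies to
$Y^*$.
\end{proof}

Consider the linear statistics
$$
X_g(\la)=\frac1\theta\sum_{y\ge1}g(y/\theta)\la'_y.
$$

\begin{lemma}
\label{l:var}
We have ${\rm Var}\,X_g\le\langle X_g\Omega,HX_g\Omega\rangle\le C$.
\end{lemma}

\begin{proof}
Write $X=X_g$. The first inequality holds because $H$ has spectral gap $1$. The
middle expression equals $-\frac12\langle\Omega,[X,[X,H]]\Omega\rangle$. The
operator $X$ commutes with $E$, and with $J_{k,y}$ for all but $O(\theta)$
values of $y$, uniformly in $k$.

By Proposition~\ref{prop:local}(b), the function
$\eps\mapsto e^{i\eps X}J_{k,y}e^{-i\eps X}$ is a finite sum of exponentials
with frequencies of modulus at most $k\|g\|_\infty/\theta$. Its norm is at most
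$13k$. Bernstein's inequality, applied to its matrix elements, gives
$$
\|[X,[X,J_{k,y}]]\|\le13k^3\|g\|_\infty^2\theta^{-2}.
$$
Summing over $y$ and $k$ with the coefficients $\theta a_k(\theta)$, we get
$\|[X,[X,H]]\|\le C$.
\end{proof}

\begin{theorem}
\label{th:shape}
Under assumption {\rm(\ref{assume})}, for every $\delta>0$,
$$
\sup_{x\ge\delta}\big|\theta^{-1}\la'_{\lceil\theta x\rceil}-\omega(x)\big|\to0
\quad\mbox{in probability}.
$$
\end{theorem}

\begin{proof}
Proposition~\ref{prop:lda}(a) with $\Psi=\Omega$ gives
$\theta^{-1}\Ex\sum g(y/\theta)n_y\to-\int g\omega'$. By (\ref{heis}),
$\Ex|\la|=\theta^2\sum(1-t^k)a_k(\theta)^2$, so
$\Ex\la'_{\lceil R\theta\rceil}\le C\theta/R$. It follows that
$\theta^{-1}\Ex\la'_{\lceil\theta x\rceil}\to\omega(x)$ for every $x>0$. By
Lemma~\ref{l:var}, $\theta^{-1}X_g\to\int g\omega$ in probability for every $g$.
This implies uniform convergence, because $\la'_y$ is nonincreasing in $y$ and
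$\omega$ is continuous and vanishes for large $x$.
\end{proof}

\subsection{Gaussian fluctuations}

Put
$$
\gamma_k(g)=\int_0^\infty g(x)\Big(\oint\sigma_x(\xi)\cos k\xi\Big)dx.
$$

\begin{theorem}
\label{th:clt}
Under assumption {\rm(\ref{assume})}, the variable $X_g-\Ex X_g$ converges in
distribution to a centered Gaussian variable with variance
$\sum_kk(1-t^k)\gamma_k(g)^2<\infty$. More precisely, let
$$
\tilde X=D^*(X_g-\Ex X_g)D,\qquad\Phi_g=\sum_k\gamma_k(g)(J_k+J_k^*).
$$
Then $e^{i\tilde X}\to e^{i\Phi_g}$ in the strong operator topology.
\end{theorem}

\begin{proof}
Write $\gamma_k=\gamma_k(g)$. By Proposition~\ref{prop:local}(b) and the uniform
continuity of $g$, for fixed $k$ we have, in operator norm,
$$
[X_g,J_k]=\frac k\theta\sum_yg(y/\theta)J_{k,y}+o(1).
$$
For $\psi\in\La$, the norm $\|HD\psi\|=\|E\psi\|$ does not depend on $\theta$.
So Proposition~\ref{prop:lda}(b) applies to $D\psi$ and gives
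\be
[\tilde X,J_k]\psi\to k(1-t^k)\gamma_k\psi,\qquad
[J_k^*,\tilde X]\psi\to k(1-t^k)\gamma_k\psi.
\label{comm}
\ee

Consider first the vector $f=\tilde X1$. It is orthogonal to $1$, and
$J_k^*f\to k(1-t^k)\gamma_k1$. This determines the limit of its scalar product
with every monomial in the power sums. By Lemma~\ref{l:var},
$\langle f,Ef\rangle\le C$, and the eigenspaces of $E$ are finite-dimensional.
Hence $f\to\sum\gamma_kJ_k1$ in norm. In particular, the variance in the
statement is finite and the field operator $\Phi_g$ is well defined.

Let $\Delta=\tilde X-\Phi_g$. We have shown that $\Delta1\to0$, and (\ref{comm})
says that $[\Delta,J_k]\psi\to0$ and $[\Delta,J_k^*]\psi\to0$. Suppose that
$\Delta\psi\to0$ for all $\psi\in\La$ of degree at most $d$. For such $\psi$ we
get $J_k^*\Delta\psi=\Delta J_k^*\psi+o(1)\to0$. Therefore
$$
\|J_k\Delta\psi\|^2=\|J_k^*\Delta\psi\|^2+k(1-t^k)\|\Delta\psi\|^2\to0,
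$$
and so $\Delta J_k\psi\to0$. By induction, $\tilde X\psi\to\Phi_g\psi$ for all
$\psi\in\La$.

Since $\La$ is a core for $\Phi_g$, this implies strong convergence of the
resolvents and of the unitary groups \cite[VIII.1.6, IX.2.16]{Kato}. Taking
vacuum expectations and replacing $g$ by its multiples gives the convergence of
characteristic functions.
\end{proof}

\subsection{Dressed charge and explicit formulas}
\label{sec:dress}

For $0<\alpha<\pi$ and a function $f$ on the circle, define the {\it dressed}
function $f^\alpha$ by the linear equation
$$
f^\alpha(\xi)=f(\xi)+\frac1{2\pi}\int_{-\alpha}^\alpha\K(\xi-\xi')f^\alpha(\xi')\,d\xi',
$$
and put $\hat f(\alpha)=f^\alpha(\alpha)$. The dressing of the constant $1$ is
the {\it dressed charge} $Z^\alpha(\xi)$. Set
$$
Z(\alpha)=Z^\alpha(\alpha),\qquad K(\alpha)=Z(\alpha)^2,\qquad
\phi_k(\alpha)=\frac1{2\pi}\int_{-\alpha}^\alpha Z^\alpha(\xi)\cos k\xi\,d\xi.
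$$
These functions depend on $t$ but not on the specialization.

\begin{proposition}
\label{prop:param}
Suppose that $W$ is strictly decreasing on $[0,\pi]$. Then the graph of $\omega$
over $0<x<W(0)$ has the one-to-one continuous parametrization
\be
x=\frac{\hat W(\alpha)}{Z(\alpha)},\qquad
\omega=\frac1{2\pi}\int_{-\alpha}^\alpha(W(\xi)-x)Z^\alpha(\xi)\,d\xi,\qquad
0<\alpha<\pi.
\label{param}
\ee
Moreover, $\oint\sigma_x\cos k\xi=\phi_k(\alpha)$.
\end{proposition}

\begin{proof}
We have $\K(\xi-\xi')\ge\K(\xi+\xi')$ for $\xi,\xi'\in[0,\pi]$. Hence $\K$
preserves the class of even functions that are nonincreasing on $[0,\pi]$, and
$v_x$ belongs to this class. Therefore $W-x+\K v_x$ is strictly decreasing on
$[0,\pi]$. It is positive at $0$ and negative at $\pi$, so it has a single zero
$\alpha$, which depends continuously on $x$. Thus $\Gamma=(-\alpha,\alpha)$,
$\sigma_x=\ind_\Gamma Z^\alpha$, and $W-x+\K v_x=W^\alpha-xZ^\alpha$. This gives
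all the formulas and the injectivity of $x\mapsto\alpha$. Finally, $\alpha\to0$
as $x\to W(0)$, and $\alpha\to\pi$ as $x\to0$ by Lemma~\ref{l:pressure}(c).
\end{proof}

The next result identifies the modes in Theorem~\ref{th:clt}. Its proof follows
M.~G.~Krein's method of varying the interval \cite{Krein}.

\begin{proposition}
\label{prop:modes}
The functions $\chi_k=k\sqrt{2\pi(1-t^k)}\,\phi_k$, $k\ge1$, form an orthonormal
basis of $L^2((0,\pi),d\alpha/K)$ and satisfy
$$
-K(K^{-1}\chi_k')'=k^2\chi_k,\qquad\chi_k(0)=0.
$$
\end{proposition}

\begin{proof}
Let $R_\pm$ be the dressings of $\K(\cdot\mp\alpha)/2\pi$. Differentiating the
dressing equation gives
$$
\partial_\alpha f^\alpha=R_+f^\alpha(\alpha)+R_-f^\alpha(-\alpha),\qquad
\partial_\xi f^\alpha=(f')^\alpha-R_+f^\alpha(\alpha)+R_-f^\alpha(-\alpha).
$$
Hence $(\hat f)'=\widehat{f'}\pm2R_-(\alpha)\hat f$, with the upper sign for
even $f$ and the lower sign for odd $f$. In particular, $Z'=2R_-(\alpha)Z$. If
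$C_k$ and $S_k$ denote $\hat f$ for $f=\cos k\xi$ and $f=\sin k\xi$, then
$$
(C_k/Z)'=-kS_k/Z,\qquad(ZS_k)'=kZC_k.
$$
The formula for $\partial_\alpha f^\alpha$ and the symmetry of the kernel also
give, for $f_1,f_2$ of equal parity,
\be
\frac d{d\alpha}\int_{-\alpha}^\alpha f_1f_2^\alpha\,d\xi=2\hat f_1\hat f_2.
\label{krein}
\ee
So $\phi_k'=ZC_k/\pi$ and $\phi_k=ZS_k/(\pi k)$. The differential equation
follows.

On odd functions $\K$ has $L^2$-norm $t<1$, so their dressing extends
continuously to $\alpha=\pi$. Integrating (\ref{krein}), we obtain
$$
\int_0^\pi S_kS_l\,d\alpha=\frac{\pi\delta_{kl}}{2(1-t^k)},
$$
which is the orthonormality. For the same reason the odd part of $R_+$ is
bounded uniformly in $\alpha$. For odd $f$ we have
$\hat f(\alpha)=f(\alpha)+\int_{-\alpha}^\alpha R_+f$. Thus $f\mapsto\hat f$ is
the identity plus a Volterra operator with bounded kernel, and it is invertible
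in $L^2(0,\pi)$. Therefore the $S_k$ are complete.
\end{proof}

\smallskip\noindent{\bf Examples.}
The {\it Hall--Littlewood--Plancherel measure} corresponds to $p_1(A)=\theta$
and $p_k(A)=0$ for $k>1$. Here $\Ex|\la|=(1-t)\theta^2$ and $W=2(1-t)\cos\xi$.
The curve (\ref{param}) joins the points $(0,2)$ and $(2(1-t),0)$. For $t=0$ we
have $Z=(1-\alpha/\pi)^{-1}$, and (\ref{param}) becomes the curve of
\cite{LS,VK}:
$$
\omega=\frac2\pi(\sin\alpha-\alpha\cos\alpha),\qquad x=\omega+2\cos\alpha.
$$

If $A$ consists of $\theta$ variables equal to $u^2\in(0,1)$, then $a_k=u^{2k}$.
In this case $\Omega$ is the normalized positive-energy part of the wave
function $B(u)^\theta|0\rangle$ of \cite{Ts} on the infinite chain.
Theorems~\ref{th:shape} and~\ref{th:clt} apply to it whether or not $W$ is
monotone.

\subsection{The first row}

Denote by $F_2$ the GUE Tracy--Widom distribution function.

\begin{theorem}
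\label{th:tw}
In addition to {\rm(\ref{assume})}, suppose that $W$ attains its maximum on the
circle only at $0$, and that $W''(0)=-2\kappa^3<0$. Then
$$
\Prob\big(\la_1\le\theta W_\theta(0)+\kappa\theta^{1/3}z\big)\to F_2(z).
$$
\end{theorem}

\begin{proof}
Let $M=\theta W_\theta(0)+\kappa\theta^{1/3}(z+o(1))$ be an integer. We use two
facts about the Macdonald polynomials $P_{\la'}(z_1,\ldots,z_M;t,0)$ with
$\la_1\le M$ \cite[VI.5.4, VI.9.5, Ex.~VI.9.1]{Mac}. They satisfy the dual
Cauchy identity
$$
\sum_\la P_\la(A)P_{\la'}(z_1,\ldots,z_M;t,0)=\exp\sum_k\frac{p_k(A)\rho_k}k,
\qquad\rho_k=(-1)^{k-1}\sum_jz_j^k.
$$
They are orthogonal on the unit torus with the weight
$\frac1{M!}\prod_{i\ne j}(z_i/z_j;t)_\infty$, and their squared norms are
$(t;t)_\infty^{1-M}b_\la/(t;t)_{n_M}$. This weight equals
$$
(t;t)_\infty^{-M}\exp\Big(-\sum_k\frac{t^k|\rho_k|^2}{k(1-t^k)}\Big)
$$
times the eigenvalue density of the Haar measure $dU$ on $U(M)$.

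Put $w_k=(1-t^k)p_k(A)$ and $\eta_k=\rho_k-w_k$. Applying Parseval's identity
and completing the squares, we get
\be
\Ex\,\frac{\ind_{\la_1\le M}}{(t;t)_{n_M}}
=\frac1{(t;t)_\infty}\int\exp\Big(-\sum_k\frac{t^k|\eta_k|^2}{k(1-t^k)}\Big)d\mu,
\label{torus}
\ee
where $d\mu=\exp\big(\sum_k(2w_k\,{\rm Re}\,\rho_k-w_k^2)/k\big)\,dU$. For a
finitely supported complex sequence $\zeta$, the same computation at $t=0$ gives
\be
\int\exp\Big(\sum_k\frac2k{\rm Re}\,\zeta_k\eta_k\Big)d\mu
=\Pi_\zeta\exp\sum_k\frac{|\zeta_k|^2}k.
\label{mgf}
\ee
Here $\Pi_\zeta$ is the probability that $\la_1\le M$ under the Schur measure
proportional to $|s_\la|^2$, with $p_k=w_k+\zeta_k$.

By \cite{BO}, $\Pi_\zeta=\det(1-II^*)$, where $I$ is the Hankel matrix
$(I_{M+a+b+1})_{a,b\ge0}$ with
$$
I_m=\oint f(\xi)\exp\Big(i\theta\int_0^\xi W_\theta-im\xi\Big),\qquad
f(\xi)=\exp\sum_k\frac{\zeta_ke^{ik\xi}-\bar\zeta_ke^{-ik\xi}}k.
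$$
Write $m=\theta W_\theta(0)+\kappa\theta^{1/3}z'$, and move the contour to
${\rm Im}\,\xi=-\theta^{-1/3}$. There the integrand is bounded by
$C\exp(-\kappa z'-c\,\theta^{2/3}({\rm Re}\,\xi)^2)$ with $c>0$. Rescaling $\xi$
by $\theta^{-1/3}$, we find that $\kappa\theta^{1/3}I_m\to f(0){\rm Ai}(z')$,
with the bound $Ce^{-\kappa z'}$. Since $|f(0)|=1$, it follows that
$\Pi_\zeta\to F_2(z)$.

By (\ref{mgf}), the mass of $\mu$ tends to $F_2(z)$. After normalization, the
$\eta_k$ tend to independent standard complex Gaussians multiplied by $\sqrt k$.
Also, $\Pi_\zeta\le1$ implies $\int|\eta_k|^2d\mu\le Ck$, which controls the
tail of the sum in (\ref{torus}). Hence (\ref{torus}) tends to
$F_2(z)(t;t)_\infty^{-1}\prod_k(1-t^k)=F_2(z)$.

The left-hand side of (\ref{torus}) differs from $\Prob(\la_1\le M)$ by at most
$C\,\Prob(\la_1=M)$. Any $\lceil\theta^{1/6}\rceil$ consecutive values of $M$
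include one with $\Prob(\la_1=M)\le\theta^{-1/6}$. Choosing such values on each
side of $\theta W_\theta(0)+\kappa\theta^{1/3}z$ completes the proof.
\end{proof}

\section{Vertex operators and plane partitions}

\subsection{Hall--Littlewood plane partitions}

A plane partition $\pi=(\pi_{ij})$ is determined by its diagonals $\la^{(l)}$,
$l\in\mathbb Z$, where $\la^{(l)}$ consists of the entries with $j-i=l$. Its
{\it Hall--Littlewood weight} is
$$
A_\pi(t)=\prod_{l\ge0}\langle e_{\la^{(l)}},Q(1)e_{\la^{(l+1)}}\rangle\,
\langle e_{\la^{(-l)}},Q(1)e_{\la^{(-l-1)}}\rangle.
$$
This is the weight of \cite{Vul,FW,Dim} written in the basis $e_\la$. It
satisfies $A_\pi(0)=1$ and
$$
\sum_\pi A_\pi(t)r^{|\pi|}=\prod_{n\ge1}\Big(\frac{1-tr^n}{1-r^n}\Big)^n.
$$
We consider the probability measure proportional to $A_\pi(t)r^{|\pi|}$, with
$r=e^{-1/\theta}$. Let $D_l$ be the Weyl operator of the specialization $A_l$
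given by
$$
p_k(A_l)=\frac{r^{k(|l|+1)/2}}{1-r^k}.
$$

\begin{lemma}
\label{l:transfer}
For $l_1\le\ldots\le l_m$ and bounded functions $F_1,\ldots,F_m$ of a diagram,
$$
\Ex\prod_jF_j(\la^{(l_j)})=
\big\langle1,\tilde F_1\,r^{(l_2-l_1)E/2}\,\tilde F_2\cdots
r^{(l_m-l_{m-1})E/2}\,\tilde F_m1\big\rangle,\qquad
\tilde F_j=D_{l_j}^*F_jD_{l_j}.
$$
In particular, $\la^{(l)}$ has the Hall--Littlewood distribution with
specialization $A_l$.
\end{lemma}

\begin{proof}
Put $T_l=Q(r^{(l+1)/2})r^{E/2}$ for $l\ge0$, and $T_l=T_{-l-1}^*$ for $l<0$.
Collecting the powers of $r$ shows that
$$
A_\pi(t)r^{|\pi|}=\prod_{l\in\mathbb Z}\langle e_{\la^{(l)}},T_le_{\la^{(l+1)}}\rangle.
$$
We claim that $T_l$ is a scalar multiple of $T_l'=D_lr^{E/2}D_{l+1}^*$. It
suffices to take $l\ge0$. We have $T_lJ_k=r^{k/2}J_kT_l$. The same relation
holds for $T_l'$, because $p_k(A_{l+1})=r^{k/2}p_k(A_l)$. Further,
$$
p_k(A_l)-r^{k/2}p_k(A_{l+1})=r^{k(l+1)/2},
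$$
so $T_l'1$ is proportional to $Q(r^{(l+1)/2})1=T_l1$. This proves the claim.

Now sum over the plane partitions with $\la^{(l)}=\emptyset$ for $|l|\ge n$. The
Weyl operators between successive insertions cancel. Normalize, let
$n\to\infty$, and use $D_n^*1\to1$.
\end{proof}

\subsection{Limit surface and the inhomogeneous free field}

For $\tau\ne0$ and $l=\lfloor2\theta\tau\rfloor$, the specializations $A_l$
satisfy (\ref{assume}) with $a_k=e^{-k|\tau|}/k$. The corresponding function $W$
is
\be
W(\xi;\tau)=\log\frac{|1-te^{-|\tau|+i\xi}|^2}{|1-e^{-|\tau|+i\xi}|^2}.
\label{Wpp}
\ee
It is strictly decreasing on $[0,\pi]$ and has a nondegenerate maximum
$$
x_*(\tau)=2\log\frac{1-te^{-|\tau|}}{1-e^{-|\tau|}}.
$$
For $0<x<x_*(\tau)$, let $\omega(x,\tau)$ and $\alpha(x,\tau)$ be given by
(\ref{param}) with this $W$. For $x\ge x_*(\tau)$, put $\omega=\alpha=0$.

Let $h(x,\tau)$ be the number of entries $\pi_{ij}\ge\theta x$ on the diagonal
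$j-i=\lfloor2\theta\tau\rfloor$. By Proposition~\ref{prop:modes}, the series
$$
G(\alpha,\tau;\alpha',\tau')=
\sum_{k\ge1}\frac{e^{-k|\tau-\tau'|}}{2k}\chi_k(\alpha)\chi_k(\alpha')
$$
is a Green function of the operator $-{\rm div}(K(\alpha)^{-1}\nabla)$ in the
strip $0<\alpha<\pi$, $\tau\in\mathbb R$, vanishing at $\alpha=0$. Integrals of
$G$ are understood term by term.

\begin{theorem}
\label{th:pp}
Fix $0\le t<1$ and let $\theta\to\infty$.

{\rm(a)} The function $\omega$ extends continuously to $\tau=0$. For every
$\delta>0$, we have $\theta^{-1}h\to\omega$ in probability, uniformly in
$x\ge\delta$ and $\tau\in\mathbb R$.

{\rm(b)} Let $\tau_1,\ldots,\tau_m$ be nonzero, and let $g_1,\ldots,g_m$ be
continuous with compact support in $(0,\infty)$. Then the variables
$$
\int_0^\infty g_j(x)\big(h(x,\tau_j)-\Ex h(x,\tau_j)\big)dx
$$
converge jointly to centered Gaussian variables with covariances
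$$
\frac1\pi\iint g_i(x)g_j(x')\,
G\big(\alpha(x,\tau_i),\tau_i;\alpha(x',\tau_j),\tau_j\big)\,dx\,dx'.
$$

{\rm(c)} For $\tau\ne0$, the largest entry on the diagonal
$\lfloor2\theta\tau\rfloor$, centered by $\theta x_*(\tau)$ and divided by
$\big(\theta\sum_kk(1-t^k)e^{-k|\tau|}\big)^{1/3}$, converges in distribution to
$F_2$.
\end{theorem}

\begin{proof}
(a) Each $\tau\ne0$ is covered by Lemma~\ref{l:transfer},
Theorem~\ref{th:shape}, and Proposition~\ref{prop:param}. Adjacent diagonals
differ by a horizontal strip, so $h$ changes by at most $1$ from one diagonal to
the next. Hence $\omega$ is uniformly Lipschitz in $\tau$, and the convergence
extends to $\tau=0$ and is locally uniform in $\tau$. Finally, $h$ is
nonincreasing as we move away from the main diagonal, and $x_*(\tau)\to0$ as
$|\tau|\to\infty$.

(b) The $j$th variable is $X_{g}-\Ex X_{g}$ on the corresponding diagonal, with
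$g(y/\theta)$ replaced by the average of $g_j$ over $((y-1)/\theta,y/\theta]$.
By the proof of Lemma~\ref{l:var}, replacing this average by $g_j(y/\theta)$
gives an error whose variance tends to zero.

Order the $\tau_j$ increasingly. By Lemma~\ref{l:transfer} and the strong
convergence in Theorem~\ref{th:clt}, the joint characteristic function at the
point $(1,\ldots,1)$ tends to
$$
\big\langle1,e^{i\Phi_1}e^{-(\tau_2-\tau_1)E}e^{i\Phi_2}\cdots
e^{-(\tau_m-\tau_{m-1})E}e^{i\Phi_m}1\big\rangle.
$$
Here $\Phi_j=\sum_k\gamma_{k,j}(J_k+J_k^*)$, and
$\gamma_{k,j}=\int g_j(x)\phi_k(\alpha(x,\tau_j))\,dx$ by
Proposition~\ref{prop:param}. By (\ref{heis}), this expression equals
$$
\exp\Big(-\frac12\sum_{i,j}\sum_kk(1-t^k)\gamma_{k,i}\gamma_{k,j}
e^{-k|\tau_i-\tau_j|}\Big).
$$
Other points are obtained by rescaling the $g_j$. Since
$k(1-t^k)\phi_k(\alpha)\phi_k(\alpha')=\chi_k(\alpha)\chi_k(\alpha')/(2\pi k)$,
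we get the stated covariance.

(c) Apply Theorem~\ref{th:tw}, noting that $W_\theta(0)=x_*(\tau)+O(1/\theta)$.
\end{proof}

\smallskip\noindent{\bf Remark.}
By Lemma~\ref{l:pressure}(c), $\omega(0+,\tau)=2\log(1+e^{-|\tau|})$. This does
not depend on $t$ and agrees with the boundary of the base found in \cite{Dim}.
The other boundary $x_*(\tau)$ does depend on $t$.

\smallskip\noindent{\bf Remark.}
Dividing the limit field by $Z(\alpha)$ replaces the operator
$-{\rm div}(K^{-1}\nabla)$ by the Schr\"odinger operator
$-\partial_\alpha^2-\partial_\tau^2+Z\,(1/Z)''$. For $t=0$ the function
$1/Z=1-\alpha/\pi$ is linear, and we recover the ordinary Gaussian free field.
This is the case of a trivial potential in the terminology of \cite{KP}. In
general,
$$
Z(0)=1,\qquad Z'(0)=\frac{1+t}{\pi(1-t)},\qquad Z(\pi-)=\infty,
$$
so $1/Z$ is linear only for $t=0$. Thus for $t>0$ the variable Luttinger
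parameter cannot be removed by rescaling the field.

\end{document}
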